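\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip \smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\L{\mathbb{L}}
\def\e{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\slack}{slack}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
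\newcommand{\bo}{\mathbf{0}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\br}{\mathbf{r}}

\begin{document}
\title[Exponents in Poissonian LPP with general weights]{Fluctuation and Time Correlation Exponents in Poissonian Last Passage Percolation with General Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_n$ be the last passage time over distance $n$ in a planar Poisson process whose points carry i.i.d.\ nonnegative weights with tail exponent $\alpha\in(2,\infty]$. No exact solution of this model is known unless the nonzero weights are all equal. We prove that $T_n$ fluctuates on the scale $n^{\chi+o(1)}$, and its geodesic on the scale $n^{(1+\chi)/2+o(1)}$, where $\chi=\max\{\frac13,\frac{3}{2\alpha-1}\}$. Thus the KPZ exponents $1/3$ and $2/3$ hold for every nonzero bounded weight law, and in general exactly when $\alpha\ge5$. This is the phase diagram predicted by Zhang, by Krug, and by Biroli, Bouchaud and Potters. For $\alpha>4$ we also show that the two time correlation exponents are $\chi$ and $2\chi$. The values found by Basu and Ganguly in the exponential model therefore persist for all $\alpha\geq 5$ and change below $5$. The proof removes or inserts a strip of the environment along a competition interface, and uses no integrable input.
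\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $\Pi$ be a Poisson process of unit intensity in the plane, whose points $(x,t)$ carry i.i.d.\ weights distributed as $\omega\ge0$. A \emph{path} is the graph of a $1$-Lipschitz function of the time $t$. Its weight $|\pi|$ is the sum of the weights on it, the starting point excluded. We write $u\preceq v$ if some path leads from $u$ to $v$, and $T(u,v)$ for the largest weight of such a path ($-\infty$ if there is none). A maximizing path is a \emph{geodesic}. The same notation is used when $v$ is replaced by a line $\L_n=\{t=n\}$. Put $\bn=(0,n)$ and $T_n=T(\bo,\bn)$. After a rotation by $45$ degrees this is Hammersley's model with random weights \cite{CP11}: $T_n$ is the weight of the heaviest increasing subsequence of a random permutation of about $n^2/2$ weighted letters.

We assume that $\P(\omega>0)>0$ and that the tail exponent
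\begin{equation}\label{e:alpha}
\alpha:=\lim_{y\to\infty}\frac{-\log\P(\omega>y)}{\log y}\in(2,\infty]
\end{equation}
exists. Every law with all moments finite has $\alpha=\infty$, and atoms are allowed. Then $\E T_n/n$ tends to a constant $\gamma\in(0,\infty)$. Set
\[
\chi=\max\Big\{\frac13,\frac{3}{2\alpha-1}\Big\},\qquad \xi=\frac{1+\chi}{2},
\]
and let $\mathrm{TF}_n$ be the largest value of $|x|$ on a geodesic from $\bo$ to $\bn$. Our main result identifies $\chi$ and $\xi$ as the fluctuation exponents.

\begin{maintheorem}\label{t:exp}
For every $1\le p<\alpha-\frac12$, as $n\to\infty$,
\[
\|T_n-\E T_n\|_p=n^{\chi+o(1)},\qquad 0\le\gamma n-\E T_n\le n^{\chi+o(1)},\qquad \E\,\mathrm{TF}_n=n^{\xi+o(1)}.
\]
In particular, $\Var T_n=n^{2/3+o(1)}$ if and only if $\alpha\ge5$.
\end{maintheorem}

The second result concerns the time correlation $\rho(n,r)=\mathrm{Corr}(T_n,T_r)$, for $1\le r\le n$.

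\begin{maintheorem}\label{t:corr}
Let $\alpha>4$. For every $\e>0$ there is $r_0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $r\ge r_0$, then $r^{2\chi-\e}\le\Cov(T_r,T_n)\le r^{2\chi+\e}$.
\item[(ii)] If $n-r\ge r_0$, then $(n-r)^{2\chi-\e}\le(1-\rho(n,r))\Var T_n\le (n-r)^{2\chi+\e}$.
\end{enumerate}
\end{maintheorem}

So for $\alpha\ge5$, up to factors $n^{o(1)}$, we have $\rho(n,r)=(\frac rn)^{1/3}$ when $r\to\infty$ and $1-\rho(n,r)=(\frac{n-r}{n})^{2/3}$ when $n-r\to\infty$. Along the way we show that the weight profile is locally diffusive.

\begin{maintheorem}\label{t:local}
Let $\alpha\ge5$ and $\delta>0$. As $s\to\infty$, uniformly in $n\ge s^{3/2+\delta}$,
\[
\|T((s,0),\bn)-T(\bo,\bn)\|_2=s^{1/2+o(1)}.
\]
\end{maintheorem}

\begin{remark}
For constant weights the exponents $1/3$ and $2/3$ are due to Baik, Deift and Johansson \cite{BDJ99} and to Johansson \cite{J00}. The probabilistic proofs for solvable models \cite{CG06,BCS06} rest on an explicit stationary measure, and none is known here. For general light-tailed weights, the concentration method of Cator and Pimentel \cite{CP11} gives the upper bound $1/2$ for the fluctuation exponent. In rotationally invariant first passage percolation, where the limit shape is likewise known, the bound $1/2-\e$ was obtained recently \cite{BSS26,AB26}.

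The formula for $\chi$, with its transition at $\alpha=5$, comes from the physics literature \cite{Z90,K91,BBP07}. Rigorous work on heavy tails includes the range $\alpha<2$ \cite{HM07} and polymers at diverging temperature \cite{DZ16,BT19}.
\end{remark}

\begin{remark}
The time correlation exponents were predicted by Ferrari and Spohn \cite{FS16}. They were proved for exponential last passage percolation by Basu and Ganguly \cite{BG18}, whose paper is our starting point, and by Ferrari and Occelli \cite{FO19}. Later work covers flat initial data \cite{BGZ21}, the KPZ equation \cite{CGH21} and the inverse-gamma polymer \cite{BSeS24}. All these models are exactly solvable. From \cite{BG18} we take the reduction of the upper bounds to a local estimate near one endpoint, the use of the FKG inequality for the lower bound, and the treatment of $1-\rho$ by linear regression.
\end{remark}

\begin{remark}
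We determine exponents only, whereas \cite{BG18} has bounds up to constants. The upper bounds use only that $\E\omega^\beta<\infty$ for all $\beta<\alpha$, so $\Var T_n\le n^{2/3+o(1)}$ for every law with five moments. The curvature of the limit shape comes from the symmetries of the Poisson process, and we make no claim about lattice models.
\end{remark}

\subsection{Key ideas and organization of the paper}
Let $h(x)$ be the passage time from $(x,0)$ to a distant line, and let $Y_s=h(s)-h(0)$. Since the limit shape is curved, $\chi=1/3$ amounts to $\Var Y_s\approx s$. To prove this we give the source $s$ a head start $k$ and let the two sources compete. The interface between their territories is determined by the past. Hence, if we remove a strip of width $w$ along its right side and close the gap, we again have a Poisson process, now with the sources closer by $w$.

The winner's geodesic does not cross the interface, so it survives the operation unless it collects a point in the strip. If it does, the loser arrives beside the last such point with almost the same weight, and can take over from there. The operation therefore costs at most $\Delta$, the oscillation of the profile over distance $w$, however often the strip is visited. It costs nothing unless the two competitors finish within $2\Delta$ of each other. Integrating over $k$ gives
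\[
\Var Y_{s+w}-\Var Y_s=O(\Delta^2).
\]
Thus, whatever the roughness of the profile at scale $w$, it grows at most diffusively beyond that scale.

This argument applies at any scale where the fluctuations exceed the largest weight. For truncated weights, it turns a fluctuation bound with exponent $\theta>1/3$ into a better one. The truncation can then be raised provided a box of size $n\times n^{(1+\theta)/2}$ rarely contains a weight $n^\theta$, that is, provided $\theta>3/(2\alpha-1)$. For the lower bound we reverse the operation and insert a strip of fresh points. This never hurts the winner, and when the race is close it helps with a probability that is not too small.

Section \ref{s:local} contains the removal argument, and Section \ref{s:upper} deduces the upper bounds. Section \ref{s:lower} reduces the lower bounds to Proposition \ref{p:key}, which is proved by insertion in Section \ref{s:gap}. Routine estimates are collected in Appendix \ref{s:app}.

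\subsection*{Notation}
If $u\preceq v$ and $v-u=(x,t)$, the \emph{diamond} $[u,v]=\{z:u\preceq z\preceq v\}$ has \emph{length} $\tau(u,v)=\sqrt{t^2-x^2}$. The maps $(t+x,t-x)\mapsto(\lambda(t+x),\lambda^{-1}(t-x))$, $\lambda>0$, preserve area and order. Hence $T(u,v)$ has the law of $T_{\tau(u,v)}$. We write $T^M$ for passage times with weights $\omega\wedge M$, and $\gamma_M$ for their time constant. The largest weight on a path $\pi$ is $\omega(\pi)$, and $\cF_t$ is generated by the points up to time $t$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$, where $N$ is the large parameter. We write $X\prec y$ if, for every $\e>0$, $X\le N^\e y$ w.o.p. When we take expectations in such bounds, the variables have moments polynomial in $N$, so the exceptional event is negligible. Throughout, $L=N^\e$ with $\e$ small. The constants $c,C>0$ depend only on the weight law and on fixed exponents.

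\section{Local fluctuations of the weight profile}\label{s:local}

Call $\theta\in(0,1)$ \emph{admissible} if $|T^M_\tau-\E T^M_\tau|\prec N^\theta$ uniformly in $0\le\tau\le N$ and $1\le M\le N^\theta$. By Lemma \ref{l:center}, this implies for each fixed $K$ that
\begin{equation}\label{e:unif}
\sup\big\{|T^M(u,v)-\gamma_M\tau(u,v)|:\ u\preceq v\text{ in }[-N^K,N^K]^2,\ \tau(u,v)\le N\big\}\prec N^\theta .
\end{equation}
Fix an admissible $\theta$ and $\eta\in(0,1)$, and set
\begin{equation}\label{e:scales}
n_0=N^{1-\eta},\qquad\sigma=n_0^\theta,\qquad w=\sqrt{n_0\sigma},\qquad b=w/n_0=\sigma/w .
\end{equation}
In this section the weights are truncated at some $M\in[1,\sigma]$, and we drop $M$ from the notation. For $n\le N$ let $g(z)=T(z,\L_n)$ and $h_n(x)=g(x,0)$.

\begin{proposition}\label{p:diff}
Uniformly in $1\le M\le\sigma$, $n\le N$ and $w\le s\le N$,
\[
\sup_{|x|\le s}|h_n(x)-h_n(0)|\prec\sigma\sqrt{s/w}.
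\]
\end{proposition}

Take $\e$ so small that $L^3b\to0$. Let $\cG$ be the event that $h_n(x)\le N^4+|x|/N$ for all $x$, and that
\begin{equation}\label{e:G}
|T(u,v)-\gamma\tau(u,v)|\le L\big(\sigma+b^2\tau(u,v)\big)\quad\text{for all }u\preceq v\text{ in }[-N^6,N^6]\times[0,N].
\end{equation}
It holds w.o.p. For the first condition, count points. For the second, apply \eqref{e:unif} at the scales $2^jn_0$, and note that $\tau^\theta\le b^2\tau$ for $\tau\ge n_0$. We begin with the oscillation at scale $w$.

\begin{lemma}\label{l:mod}
Let $f$ be $a$-Lipschitz with $0\le a\le L^3b$, and let $F(z)=\max_y\{f(y)+T((y,0),z)\}$. On $\cG$, for $t\le n$, $|x|\le2N^5$ and $|x-x'|\le w$,
\[
|F(x,t)-F(x',t)|\le C(L^2\sigma+a^2n_0),\qquad |g(x,t)-g(x',t)|\le CL^2\sigma .
\]
\end{lemma}

\begin{proof}
If $t<n_0$, then \eqref{e:G} and \eqref{e:parab} give $|F(x,t)-f(x)-\gamma t|\le C(L\sigma+a^2n_0)$. This suffices, because $aw\le\sigma+a^2n_0$.

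Let $t\ge n_0$ and take an optimal path for $F(x,t)$. Let $\vartheta(r)$ be its average velocity during the last $r$ units of time. Comparison with a geodesic from $(x,0)$ gives $\gamma\vartheta(t)^2/2\le a|\vartheta(t)|+4Lb^2$, so $|\vartheta(t)|\le C(a+\sqrt Lb)$. Passage times add along the path, so \eqref{e:G} and \eqref{e:bend} give $|\vartheta(r)-\vartheta(r/2)|\le C\sqrt Lb$ for $r\ge n_0$. After $O(\log N)$ halvings we reach $r\in[n_0,2n_0)$ with $|\vartheta(r)|\le C(a+Lb)$.

Let $z$ be the point of the path at time $t-r$. Then $z\preceq(x',t)$, and
\[
F(x,t)-F(x',t)\le T(z,(x,t))-T(z,(x',t))\le CL\sigma+\gamma r(|\vartheta(r)|+b)^2 .
\]
Exchanging $x$ and $x'$ completes the first bound. The second is the case $f=0$ with time reversed.
\end{proof}

From now on $a=L^3b$ and $\Delta=L^7\sigma$, so that both bounds in Lemma \ref{l:mod} are at most $\Delta$. It is convenient to spread out the sources. Define
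\[
H(s)=\max_x\{h_n(x)-a|x-s|\},\qquad Y_s=H(s)-H(0).
\]
The process $H$ is stationary and $a$-Lipschitz, so $\E Y_s=0$ and $|Y_s|\le a|s|$. On $\cG$, for $|s|\le3N$, the maximizers lie in $[-N^5,N^5]$, because $a\ge N^{-1/2}$. As $aw=L^3\sigma$, Lemma \ref{l:mod} then gives
\begin{equation}\label{e:Hh}
0\le H(s)-h_n(s)\le\Delta .
\end{equation}
The next lemma is the main step of the paper.

\begin{lemma}\label{l:delete}
For $0\le s\le2N$, $|k|\le N$ and every fixed $A$,
\[
\E(Y_{s+w}+k)_+-\E(Y_s+k)_+\le\Delta\,\P(0<Y_{s+w}+k\le2\Delta)+O(N^{-A}).
\]
\end{lemma}

\begin{proof}
Let $F_1,F_2$ be the profiles of Lemma \ref{l:mod} for $f_1(y)=-a|y|$ and $f_2(y)=k-a|y-s-w|$.

The difference $F_2-F_1$ is nondecreasing in $x$. To see this, let $x<x'$, and let optimal paths for $F_2(x,t)$ and $F_1(x',t)$ start at $y$ and $y'$. If $y\ge y'$ the paths meet, and we exchange their endings. If $y<y'$ we keep the paths and exchange $f_1$ with $f_2$, using that $f_2-f_1$ is nondecreasing. In both cases $F_2(x,t)+F_1(x',t)\le F_1(x,t)+F_2(x',t)$.

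Define the competition interface (compare \cite{FP05})
\[
X_t=\sup\{x:F_1(x,t)\ge F_2(x,t)\}\in[-\infty,\infty].
\]
A weight at $(x,t)$ contributes equally to $F_1$ and $F_2$, so $X_t$ depends only on the points strictly before time $t$. Form $\widetilde\Pi$ by keeping the points with $x<X_t$, deleting those with $X_t\le x\le X_t+w$, and moving the others to the left by $w$. By Lemma \ref{l:shift}, $\widetilde\Pi$ has the law of $\Pi$, and almost surely no point of $\Pi$ lies on either edge of the deleted strip. Put
\[
S=\max\{H(0),H(s+w)+k\},\qquad\widetilde S=\max\{\widetilde H(0),\widetilde H(s)+k\},
\]
where $\widetilde H$ is computed in $\widetilde\Pi$. The left side of the lemma equals $\E(S-\widetilde S)$.

Suppose that $Y_{s+w}+k\le0$. Along an optimal path for $H(0)$ we have $F_1\ge F_2$, since otherwise changing its beginning would show $H(s+w)+k>H(0)$. All its points are kept, so $\widetilde S\ge S$.

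Suppose that $Y_{s+w}+k>0$, and let $\pi$ be an optimal path for $H(s+w)$. For the same reason $F_2>F_1$ along $\pi$, so each of its points is moved or deleted. If none is deleted, the translate of $\pi$ shows that $\widetilde S\ge S$. Otherwise let $v=(x,t)$ be the last deleted point of $\pi$, and let $v'=(x-w,t)$. Then $S=F_2(v)+g(v)$. Since $x-w<X_t$, on $\cG$ we have
\[
F_1(v')\ge F_2(v')\ge F_2(v)-\Delta .
\]
Along an optimal path for $F_1(v')$ we have $F_1\ge F_2$, so all its points are kept. Continue this path by the translate of the part of $\pi$ after $v$. We obtain
\[
\widetilde S\ge F_1(v')+g(v)\ge S-\Delta .
\]
Moreover, in the original environment $H(0)\ge F_1(v')+g(v')\ge S-2\Delta$.

We have shown that $S-\widetilde S\le\Delta\mathbf 1\{0<Y_{s+w}+k\le2\Delta\}$ on $\cG$. Off $\cG$ we use $S-\widetilde S\le S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:diff}]
Let $\phi(y)=y^{2p}$ with $p\ge1$ an integer. The variables $Y_s$ and $Y_{s+w}$ have mean zero and lie in $[-N,N]$. Hence Lemma \ref{l:delete} gives
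\begin{align*}
\E\phi(Y_{s+w})-\E\phi(Y_s)&=\int_{-N}^N\phi''(k)\big[\E(Y_{s+w}+k)_+-\E(Y_s+k)_+\big]\,dk\\
&\le C_p\Delta^2\big(\E Y_{s+w}^{2p-2}+\Delta^{2p-2}\big).
\end{align*}
Summing over $s=0,w,2w,\dots$ and using induction on $p$, we get $\E Y_{jw}^{2p}\le C_p(j\Delta^2)^p$ whenever $jw\le2N$. By Markov's inequality with large $p$, a union bound and symmetry, w.o.p.\ $|Y_{jw}|\le L\Delta\sqrt{|j|}$ for all $|j|\le2N/w$. Now \eqref{e:Hh} passes from $H$ to $h_n$, and Lemma \ref{l:mod} covers the points between multiples of $w$. Since $\e$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of upper bounds}\label{s:upper}

\subsection{Improving an admissible exponent}
We first give a condition under which the truncation can be raised.

\begin{lemma}\label{l:heavy}
Let $1\le\sigma\le\sigma'\le N$ satisfy $N^{3/2}(\sigma')^{1/2}\,\P(\omega>\sigma)\le C$. If $|T^\sigma_\tau-\gamma_\sigma\tau|\prec\sigma'$ uniformly in $\tau\le N$, then $T^{\sigma'}_\tau-T^\sigma_\tau\prec\sigma'$ uniformly in $\tau\le N$.
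\end{lemma}

\begin{proof}
Call a point heavy if its weight exceeds $\sigma$. The number of heavy points in $\{|x|\le j\sqrt{N\sigma'},\ 0\le t\le N\}$ is Poisson with mean at most $Cj$. So w.o.p.\ it is at most $Lj$ for every integer $j\ge1$. By discretization (Appendix \ref{s:app}), w.o.p.\ $|T^\sigma-\gamma_\sigma\tau|\le L\sigma'$ for all diamonds inside $[\bo,(0,N)]$.

Suppose that a geodesic for $T^{\sigma'}_\tau$ has $J$ heavy points and reaches distance $d$ from the axis. With weights truncated at $\sigma$, it still has weight at least $T^\sigma_\tau-J\sigma'$. By \eqref{e:bend}, $d^2\le CN\sigma'(L+J)$. Hence $J\le CL\sqrt{L+J}$, so $J\le CL^2$. Finally $T^{\sigma'}_\tau-T^\sigma_\tau\le J\sigma'$.
\end{proof}

\begin{proposition}\label{p:improve}
Let $\theta>1/3$ be admissible, and let $\eta\in(0,1)$ and $\beta<\alpha$ satisfy $\beta\theta(1-\eta)\ge(3+\theta)/2$. Then $\theta'=\theta-\eta(3\theta-1)/4$ is admissible.
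\end{proposition}

\begin{proof}
Use the scales \eqref{e:scales}. Put $W=N^{(1+\theta)/2}$ and $\sigma'=\sigma\sqrt{W/w}=N^{\theta'}$. In the first two steps $M\le\sigma$, and we again drop it from the notation.

\emph{Step 1: point-to-line passage times.} Let $n\le N$. By \eqref{e:unif}, \eqref{e:parab} and \eqref{e:bend}, w.o.p.\ every geodesic for $h_n(0)$ stays within $LW$ of the axis. So $h_n(0)$ and $h_n(3LW)$ agree w.o.p.\ with two i.i.d.\ variables, namely the passage times restricted to disjoint strips. By Proposition \ref{p:diff} these differ by at most $L^2\sigma'$ w.o.p. For i.i.d.\ $Z,Z'$ we have
\begin{equation}\label{e:symm}
\P(|Z-\mathrm{med}\,Z|>y)\le2\P(|Z-Z'|>y).
\end{equation}
Therefore $|h_n(0)-e(n)|\prec\sigma'$, where $e(n)=\E h_n(0)$.

Restarting from the endpoint of a geodesic shows that $e$ is superadditive, and $e(n)/n\to\gamma$ by \eqref{e:unif}. Thus $e(n)\le\gamma n$. In the other direction, if $2n\le N$ then w.o.p.
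\[
h_{2n}(0)\le h_n(0)+\sup_{|x|\le LW}T((x,n),\L_{2n}).
\]
Apply Proposition \ref{p:diff} to the supremum. The condition on $M$ persists when $N$ increases, so for every $\e>0$ and all $n$ we get $e(2n)-2e(n)\le C(n\vee N)^{\theta'+\e}$. Hence, for $n\le N$,
\[
\gamma n-e(n)=\sum_{j\ge0}2^{-j-1}\big(e(2^{j+1}n)-2e(2^jn)\big)\le CN^{\theta'+\e}.
\]
We conclude that $|h_n(0)-\gamma n|\prec\sigma'$.

\emph{Step 2: point-to-point passage times.} The segment joining the two side corners of a diamond of length $\tau$ cuts off a triangle, its lower half. The passage time from the bottom corner to that segment has the law of $h_{\tau/2}(0)$. Also $T_\tau\le h_\tau(0)$. So Step 1 and discretization show that, w.o.p., every diamond $[u,v]\subset[\bo,(0,N)]$ satisfies $T(u,v)\le\gamma\tau(u,v)+L\sigma'$ and has a point $z$ on that segment with
\[
T(u,z)\ge\gamma\tau(u,v)/2-L\sigma'.
\]
For this point $\tau(z,v)=\tau(u,z)\le\tau(u,v)/2$, and the upper bound on $T(u,z)$ gives $\gamma\tau(z,v)\ge\gamma\tau(u,v)/2-2L\sigma'$. Consequently
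\[
\gamma\tau(u,v)-T(u,v)\le3L\sigma'+\gamma\tau(z,v)-T(z,v).
\]
After $O(\log N)$ repetitions the length is at most $1$. Therefore $|T_\tau-\gamma\tau|\prec\sigma'$ for $\tau\le N$.

\emph{Step 3: raising the truncation.} The hypothesis on $\beta$ gives $N^{3/2}(\sigma')^{1/2}\sigma^{-\beta}\le1$. So Lemma \ref{l:heavy} applies, and $|T^M_\tau-\gamma_\sigma\tau|\prec\sigma'$ also for $\sigma\le M\le\sigma'$.
\end{proof}

From now on the weights are not truncated.

\begin{corollary}\label{c:main}
Fix $\e,K>0$. W.o.p., for all $u\preceq v$ in $[-N^K,N^K]^2$ with $\tau(u,v)\le N$, and all paths $\pi$ from $u$ to $v$,
\begin{equation}\label{e:main}
T(u,v)\ge\gamma\tau(u,v)-N^{\chi(1+\e)},\qquad|\pi|\le\gamma\tau(u,v)+\big(N^\chi+\omega(\pi)\big)^{1+\e}.
\end{equation}
\end{corollary}

\begin{proof}
We claim that every $\theta_*\in(\chi,1)$ is admissible. Since $\theta_*(\alpha-\frac12)>\frac32$, there are $\beta<\alpha$ and $\eta_*>0$ such that the inequality in Proposition \ref{p:improve} holds for all $\theta\ge\theta_*$ and $\eta\le\eta_*$. All exponents close to $1$ are admissible by Lemma \ref{l:base}. Each use of the proposition with $\eta=\eta_*$ lowers the exponent by at least $\eta_*(3\theta_*-1)/4$. With a smaller $\eta$ in the last step we arrive at $\theta_*$.

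Fix $\theta>\chi$ close to $\chi$, and let $M$ range over the numbers $2^jN^\theta$, $j\ge0$. By \eqref{e:unif} at scale $M^{1/\theta}$, w.o.p.\ $T^M(u,v)\le\gamma\tau(u,v)+M^{1+\e/2}$ for all these $M$ and all $u,v$. Taking the least $M\ge\omega(\pi)$ proves the second bound.

Next apply Lemma \ref{l:heavy} at scale $M^{1/\theta}$ with $\sigma=M$ and $\sigma'=2M$. Together with \eqref{e:unif} it gives $\gamma_{2M}-\gamma_M\le M^{1-1/\theta+o(1)}$. Summing over $M$ yields $N(\gamma-\gamma_{N^\theta})\le N^{\theta+o(1)}$. The first bound now follows from $T\ge T^{N^\theta}$ and \eqref{e:unif}.
\end{proof}

Let $\cA_N$ be the event that \eqref{e:main} holds at every scale $N'\ge N$. It holds w.o.p., by the corollary at the scales $2^jN$ with $\e/2$ in place of $\e$.

\subsection{Geodesics near an endpoint}
A \emph{target} at time $n$ is either a point $(x,n)$ or the line $\L_n$. Its \emph{offset} is $|x|$ in the first case and $0$ in the second. For a path $\Gamma$ from $\bo$ to the target, and $1\le r\le n$, let
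\[
V_r=\sup_t\frac{|\Gamma(t)|}{t\vee r},\qquad\Omega_r=\omega(\Gamma|_{[0,r]}).
\]
We compare directions over dyadic scales, as in \cite{N95,BSaS19}. Let $r_j=2^jr\wedge n$ for $j=0,\dots,J$, where $J$ is the first index with $r_J=n$. We claim that on $\cA_r$, if the weight of $\Gamma$ is within $1$ of the maximum, then
\begin{equation}\label{e:chain}
V_r\le\frac{\text{offset}}{n}+C\sum_{j=0}^J\sqrt{E_j/r_j},\qquad E_j=(r_j^\chi+\Omega_{r_j})^{1+\e}.
\end{equation}
Indeed, \eqref{e:main} and \eqref{e:bend} give $|\Gamma(t)-t\Gamma(r_j)/r_j|\le C\sqrt{r_jE_j}$ for $t\le r_j$. If the target is a line, \eqref{e:parab} also gives $|\Gamma(n)|\le C\sqrt{nE_J}$. Summing over the scales proves \eqref{e:chain}.

\begin{lemma}\label{l:wander}
Let $\theta\in(\chi,1)$ and $\beta<\alpha$ satisfy $\theta(\beta-\frac12)>\frac32$. Uniformly over targets at times $n\ge r$ with offset at most $r^\xi$, and over $y\ge1$,
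\[
\P\big(\text{some geodesic has }rV_r^2+\Omega_r>yr^\theta\big)\le Cr^{-c}y^{1/2-\beta}.
\]
\end{lemma}

\begin{proof}
Note that $\beta>2$. Take $\e$ small and $r$ large, and let $\nu\in[\frac12r^{(\theta-1)/2},1]$. Suppose that $\cA_r$ holds and $\nu<V_r\le2\nu$. The offset and the terms $r_j^\chi$ contribute $o(\nu)$ to \eqref{e:chain}. So for some $j$ we have $\Omega_{r_j}^{1+\e}\ge c\nu^2r_j2^{-\e j}$, and hence $\Omega_{r_j}\ge c\nu^2r_j^{1-2\e}$. This weight lies in $\{|x|\le2\nu r_j,\ 0\le t\le r_j\}$. The probability that there is such a point is at most
\[
C\sum_j\nu r_j^2\big(\nu^2r_j^{1-2\e}\big)^{-\beta}\le C\nu^{1-2\beta}r^{2-\beta+2\e\beta}.
\]
Sum this over dyadic multiples of $\nu_0=\frac12\sqrt y\,r^{(\theta-1)/2}$. The result is $Cy^{1/2-\beta}$ times $r$ to the power $\frac32-\theta(\beta-\frac12)+2\e\beta<0$. Since $V_r\le1$, only $y\le4r$ matters here, and $\P(\cA_r^c)$ can be absorbed.

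If $V_r\le\nu_0$, the event in the lemma requires a weight above $yr^\theta/2$ in a fixed region of area $2\nu_0r^2$. Its probability satisfies the same bound.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t:exp}]
By Lemma \ref{l:wander},
\begin{equation}\label{e:VOmega}
\|rV_r^2+\Omega_r\|_p\le r^{\chi+o(1)}\qquad\text{for }p<\alpha-\tfrac12,
\end{equation}
with the supremum over geodesics understood. For $r=n$ this bounds $\E\,\mathrm{TF}_n$. On $\cA_n$ we have $|T_n-\gamma n|\le(n^\chi+\Omega_n)^{1+\e}$. The complement of $\cA_n$ is negligible by H\"older's inequality, since $\|T_n\|_\beta\le Cn^2$ for $\beta<\alpha$. Therefore
\begin{equation}\label{e:Lp}
\|T_n-\gamma n\|_p\le n^{\chi+o(1)}\qquad\text{for }p<\alpha-\tfrac12 .
\end{equation}
Finally $\E T_n\le\gamma n$ by superadditivity.
\end{proof}

Let $q=(1-\chi)(\alpha-\frac12)$. Then $q=\alpha-2$ for $\alpha\le5$, and $q\ge3$ for $\alpha\ge5$.

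\begin{lemma}\label{l:incr}
Let $1\le p<q$. Let $Q$ be a target at time $n\ge4r$ with offset at most $r^\xi$, and let $z=(y,t)$ with $|y|\le r^\xi$ and $0\le t\le r$. Then, uniformly in $Q$ and $z$,
\[
\big\|\big(T(\bo,Q)-T(z,Q)-\gamma t\big)_+\big\|_p\le r^{\chi+o(1)}.
\]
\end{lemma}

\begin{proof}
Let $Z=T(\bo,Q)-T(z,Q)$, and let $\Gamma$ be a geodesic from $\bo$ to $Q$. Let $R$ be the first of $4r,8r,\dots$ such that $R>n$ or $|\Gamma(R)|\le R/4$. If $R\le n$, then $z\preceq v:=(\Gamma(R),R)$ and $Z\le T(\bo,v)-T(z,v)$. In all cases $Z\le T_{2R}$.

On $\cA_r\cap\{R=4r\}$, \eqref{e:main} and \eqref{e:parab} give
\[
Z-\gamma t\le CrV_{4r}^2+C(r^\chi+\Omega_{4r})^{1+\e},
\]
and \eqref{e:VOmega} applies. The event $\cA_r^c\cap\{R=4r\}$ is negligible. For $R'\in\{8r,16r,\dots\}$, Lemma \ref{l:wander} at scale $R'/2$ gives $\P(R=R')\le(R')^{-q+o(1)}$. Also \eqref{e:Lp}, with exponent close to $\alpha-\frac12$, gives
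\[
\E[T_{2R'}^p;\,T_{2R'}>3\gamma R']\le(R')^{p-q+o(1)}.
\]
(If $\alpha=\infty$, read $q$ as an arbitrarily large number.) Hence $\sum_{R'}\E[T_{2R'}^p;R=R']\le C$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t:corr}]
Here $q>2$. We have $T_n-T(\br,\bn)\ge T_r$. So Lemma \ref{l:incr} and \eqref{e:Lp} give
\begin{equation}\label{e:incr}
\|T_n-T(\br,\bn)-\gamma r\|_2\le r^{\chi+o(1)};
\end{equation}
for $n<4r$, \eqref{e:Lp} alone suffices. Since $T(\br,\bn)$ is independent of $T_r$, the Cauchy--Schwarz inequality gives (i). By \eqref{e:incr} with time reversed, $\Var(T_n-T_r)\le(n-r)^{2\chi+o(1)}$. Now (ii) follows from $\rho\ge0$ (the FKG inequality) and
\begin{equation}\label{e:regress}
(1-\rho^2)\Var T_n=\min_{\lambda\in\R}\Var(T_n-\lambda T_r).\qedhere
\end{equation}
\end{proof}

\section{Proof of lower bounds}\label{s:lower}

For $\alpha<5$ the lower bounds come from a single large weight. For $\alpha\ge5$ they rest on the following estimate, whose proof occupies Section \ref{s:gap}.

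\begin{proposition}\label{p:key}
Let $\alpha\ge5$ and $N=s^{10}$. As $s\to\infty$,
\[
\E\big(T((s,0),\L_N)-T(\bo,\L_N)\big)^2\ge s^{1-o(1)}.
\]
\end{proposition}

We also need that local increments hardly depend on the target. The next lemma is a weak form of local stationarity (compare \cite{BBS21}), which follows from planarity and curvature.

\begin{lemma}\label{l:LS}
Fix $\kappa\in(0,1-\xi)$. Let $R$ be large, $0<s\le R^\xi$ and $I=\{(x,R):|x|\le R^{\xi+\kappa}\}$. There are $\cF_R$-measurable intervals $J(x)$, $|x|\le s$, with the following properties.
\begin{enumerate}
\item[(a)] $T((x,0),z)-T(\bo,z)\in J(x)$ for all $z\in I$, and $\E\sup_x|J(x)|\le CsR^{\xi+\kappa-1}$.
\item[(b)] Let $Q$ be $\bn$ or $\L_n$, with $n\ge R$. With probability at least $1-CR^{-c}$, for every $|x|\le s$ some geodesic from $(x,0)$ to $Q$ meets $I$, and $T((x,0),Q)-T(\bo,Q)\in J(x)$.
\end{enumerate}
\end{lemma}

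\begin{proof}
Let $z_\pm$ be the endpoints of $I$, and let $J(x)$ have endpoints $T((x,0),z_\pm)-T(\bo,z_\pm)$. The inequality \eqref{e:quad} gives the inclusion in (a), and also
\[
|J(x)|\le T((s,0),z_+)-T((-s,0),z_+)+T((-s,0),z_-)-T((s,0),z_-).
\]
The lengths of these four diamonds differ by at most $CsR^{\xi+\kappa-1}$. So \eqref{e:lip} completes (a).

By Lemma \ref{l:wander}, with the stated probability the geodesics from $(\pm s,0)$ meet $I$. By planarity, so does some geodesic from each point in between. If those from $(x,0)$ and $\bo$ meet $I$ at $z$ and $z'$, then
\[
T((x,0),z')-T(\bo,z')\le T((x,0),Q)-T(\bo,Q)\le T((x,0),z)-T(\bo,z).\qedhere
\]
\end{proof}

We shall use the following consequence of H\"older's inequality. If $p>p'\geq1$, then
\begin{equation}\label{e:holder}
\|Z\|_p\le N^{\zeta+o(1)}\ \text{ and }\ \P(|Z|>N^{\zeta-c})\le N^{-c}\quad\Longrightarrow\quad\|Z\|_{p'}\le N^{\zeta-c'}
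\end{equation}
for some $c'>0$ and all large $N$.

\begin{proof}[Proof of Theorem \ref{t:local}]
We may assume $\delta<1$. Let $R=s^{3/2+\delta}$. For $Q=\bn$ or $\L_n$ with $n\ge R$, put $Y_Q=T((s,0),Q)-T(\bo,Q)$. Apply Lemma \ref{l:incr} with $r=s^{3/2}$, once from each source. It gives $\|Y_Q\|_{5/2}\le s^{1/2+o(1)}$, which includes the upper bound.

Let $Y$ and $Y'$ be two such variables, possibly with different targets, computed in Poisson environments that agree up to time $R$. By Lemma \ref{l:LS} with small $\kappa$, both lie in $J(s)$ except with probability $s^{-c}$, and $\E|J(s)|\le s^{1/2-\delta/4}$. So \eqref{e:holder} gives $\|Y-Y'\|_2\le s^{1/2-c}$. Taking for $Y'$ the variable in Proposition \ref{p:key} proves the lower bound.
\end{proof}

If $Y'$ is instead obtained from $Y_Q$ by resampling the environment after time $R$, the same estimate shows that
\begin{equation}\label{e:early}
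\big\|\E[Y_Q\mid\cF_R]\big\|_2\ge s^{1/2-o(1)},\qquad R=s^{3/2+\delta}.
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:corr}(i)]
Let $\cH$ be generated by the marked points in a deterministic subset of $\R^2\times[0,\infty)$. The FKG inequality for the remaining points gives
\begin{equation}\label{e:FKG}
\Cov(T_r,T_n)\ge\Cov\big(\E[T_r\mid\cH],\E[T_n\mid\cH]\big).
\end{equation}

\emph{The case $\alpha\ge5$.} Fix a small $\delta_1>0$, and let $m=r^{1-\delta_1}$ and $\cH=\cF_m$. For the targets $Q_1=\br$, $Q_2=\bn$ and $Q_3=\L_r$ put
\[
A_i=\E[T(\bo,Q_i)\mid\cF_m],\qquad U_i=T(\bo,Q_i)-T((0,m),Q_i)-\gamma m .
\]
Then $A_i-\E[U_i\mid\cF_m]$ is a constant. By Lemma \ref{l:incr} and the inequality $U_i\ge T_m-\gamma m$, we have $\|U_i\|_{5/2}\le m^{1/3+o(1)}$.

Take $\kappa$ much smaller than $\delta_1$. By Lemma \ref{l:wander}, except with probability $r^{-c}$,
\[
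U_i=\max_{|x|\le m^{2/3+\kappa}}\big\{T(\bo,(x,m))+T((x,m),Q_i)-T((0,m),Q_i)\big\}-\gamma m .
\]
Apply Lemma \ref{l:LS} to the environment after time $m$, with $s=m^{2/3+\kappa}$ and $R=r-m$. Except with probability $r^{-c}$, it bounds $|U_i-U_3|$ by a variable of mean at most $m^{1/3}r^{-\delta_1/4}$. By \eqref{e:holder}, $\|U_i-U_3\|_2\le m^{1/3-c}$. It follows that
\[
\Cov(A_1,A_2)\ge\Var A_3-m^{2/3-c}
\]
for some $c=c(\delta_1)>0$.

Now use \eqref{e:early} with $R=m$ and $Q=\L_r$. The conditional expectation there is a difference of two variables that both have the law of $A_3$. So $\Var A_3\ge m^{1/(3/2+\delta)-o(1)}$ for every small $\delta>0$. Thus $\Cov(A_1,A_2)\ge m^{2/3-o(1)}$, and $\delta_1$ was arbitrary.

\emph{The case $4<\alpha<5$.} Fix $\theta>\chi$. Let $\cH$ be generated by the points of weight at least $r^\theta$ in $[-r^\xi,r^\xi]\times[r/3,2r/3]$, and let $\cE$ be the event that there is such a point. Since $1+\xi=\alpha\chi$, we have $\P(\cE)=r^{-\alpha(\theta-\chi)+o(1)}$.

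The remaining points are distributed as $\Pi$ conditioned on $\cE^c$, so they satisfy \eqref{e:main} w.o.p. Passing through a heavy point therefore gives
\begin{equation}\label{e:plant}
\E[T_r\mid\cH]\ge\gamma r+\tfrac34r^\theta\quad\text{on }\cE .
\end{equation}
Using $T_n\ge T_r+T(\br,\bn)$ and \eqref{e:incr}, we also get $\E[T_n\mid\cH]\ge\E T_n+\frac12r^\theta$ on $\cE$. On $\cE^c$ each of the two conditional expectations takes its minimal value, which is at most its mean. So both remain increasing functions after $\frac12r^\theta\mathbf 1_\cE$ is subtracted. By the FKG inequality their covariance is at least $\frac14r^{2\theta}\Var\mathbf 1_\cE$. Let $\theta\downarrow\chi$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:corr}(ii)]
Condition $T_n-\lambda T_r$ on the points after time $r$. This does not increase the variance, and it replaces $T_r$ by a constant. Reversing time and writing $m=n-r$, we obtain from \eqref{e:regress} and part (i) that
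\[
2(1-\rho)\Var T_n\ge\Var\E[T_n\mid\cF_m]\ge\frac{\Cov(T_m,T_n)^2}{\Var T_m}\ge m^{2\chi-o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{t:exp}]
For the first statement it suffices to take $p=1$. If $\alpha\ge5$, Theorem \ref{t:corr}(i) with $r=n$ gives $\Var T_n\ge n^{2/3-o(1)}$. We conclude by \eqref{e:Lp} and the inequality $\|Z\|_2\le\|Z\|_1^{1/4}\|Z\|_3^{3/4}$. If $2<\alpha<5$, the proof of \eqref{e:plant} applies unchanged with $r=n$. It gives $\E(T_n-\E T_n)_+\ge\frac34n^\theta\P(\cE)$, and we let $\theta\downarrow\chi$.

Suppose that $\E\,\mathrm{TF}_n\le n^{\xi-2\delta}$ along a sequence, for some small $\delta>0$. Let $r=n^{1-\delta}$, $s=r^\xi$ and $T'=T((s,0),(s,n))$. Except with probability $O(n^{-\delta})$, the variables $T_n$ and $T'$ equal the i.i.d.\ passage times restricted to the disjoint strips of width $s$ around their axes.

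On the other hand, a geodesic for either one can be rerouted, during its first and last $r$ units of time, to the endpoints of the other. By Lemma \ref{l:wander} and \eqref{e:main}, for any fixed $\theta>\chi$ this costs at most $r^\theta$, except with probability $n^{-c}$. Take $\theta$ close to $\chi$. Then \eqref{e:symm} shows that $T_n$ is within $n^{\chi-c}$ of a constant, except with probability $n^{-c}$. By \eqref{e:Lp} and \eqref{e:holder}, this contradicts the first statement.
\end{proof}

\section{Opening a gap along the interface}\label{s:gap}

We now prove Proposition \ref{p:key}. Throughout, $\alpha\ge5$ and $N=s^{10}$. Write $h(y)=T((y,0),\L_N)$, $Y_y=h(y)-h(0)$ and $\Phi(y)=\E Y_y^2$. Fix $c_0\in(0,1)$ with $\P(\omega\ge5c_0)>0$.

\subsection{The coupling}
Fix $y\in[0,s]$ and $k\in\R$. Let $F_1(z)=T(\bo,z)$ and $F_2(z)=k+T((y,0),z)$, and put
\[
B_t=\{x\le y+t:F_1(x,t)\ge F_2(x,t)\},\qquad X_t=\sup B_t .
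\]
The set $B_t$ contains $(-\infty,y-t)$, and it is a half-line by \eqref{e:quad}. As before, $X_t$ depends only on the points strictly before time $t$. For $t<y/2$ we have $X_t=y-t$.

The curve $X$ is $1$-Lipschitz. Indeed, let $x\in B_t$ and $\delta>0$. If $x-\delta\notin B_{t+\delta}$, then $F_2>F_1$ along a geodesic from $(y,0)$ to $(x-\delta,t+\delta)$. But at time $t$ this geodesic is at or to the left of $x$, a contradiction. In the same way, using a geodesic from $\bo$, $x\notin B_t$ implies $x+\delta\notin B_{t+\delta}$.

For $w>0$ form $\Pi^+$ as follows. Move the points with $x>X_t$ to the right by $w$, and fill the \emph{gap} $\{X_t<x<X_t+w,\ 0<t\le N\}$ with independent weighted Poisson points. By Lemma \ref{l:shift}, $\Pi^+$ has the law of $\Pi$. Let
\[
S=\max\{h(0),h(y)+k\},\qquad S^+=\max\{h^+(0),h^+(y+w)+k\},
\]
where $h^+$ is computed in $\Pi^+$. As in Lemma \ref{l:delete}, there is an optimal path for $S$ whose points all lie on the same side of $X$ as its source. Hence $S^+\ge S$, whatever the gap contains. Since $\int(\E(Y+k)_+-k_+)\,dk=\frac12\E Y^2$ for a centered variable $Y$, we have
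\begin{equation}\label{e:Phi}
\Phi(y+w)-\Phi(y)=2\int_\R\E(S^+-S)\,dk\ge0 .
\end{equation}

To bound this from below we need a nearly optimal path that crosses the interface. Let $\cM_y$ be the event that there are paths from $\bo$ and from $(y,0)$ to $\L_N$ that share a point of $\Pi$ before time $2N/3$ and whose weights are within $c_0$ of $h(0)$ and $h(y)$. We take these paths to be linear between their Poisson points. Then
\begin{equation}\label{e:merge}
\P(\cM_y)\to1\quad\text{uniformly in }0<y\le s .
\end{equation}
To see this, use Lemma \ref{l:LS} with $R=N/2$ and $\kappa=1/10$, so that $\E|J(y)|\to0$. Take a geodesic from $(y,0)$ through a point $z\in I$. A geodesic from $\bo$ to $z$, continued along the first one, has weight at least $h(0)-|J(y)|$. By Lemma \ref{l:wander} and \eqref{e:main}, with probability tending to $1$ the common part collects positive weight before time $2N/3$.

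We also need to know that these paths are not too steep locally. Let $R_0$ be the least power of $2$ exceeding $L^2$. Write $\cA$ for the event $\cA_{R_0}$ with parameters $\e/3$ and $K=1/\e$; it holds w.o.p. For a power of two $R\ge R_0$, call $z$ \emph{$R$-regular} if the following holds for each power of two $R'\ge R$: every point below $\L_N$ that can be reached from $z$ within time $2R'$ has weight at most $R'/L$.

If $z$ is $R$-regular, the right side of \eqref{e:chain} for paths from $z$ to $\L_N$, with $r=R$, is at most $CL^{-1/4}\log N$. Together with \eqref{e:main}, this gives the following fact on $\cA$.

\begin{itemize}
\item[$(*)$] Let $z=(x,t)$ be $R$-regular, with $|x|\le2N$ and $0\le t\le N-R$. Take a path from $z$ to $\L_N$ whose weight is within $1$ of the maximum. At time $t+R$ it is within $R/4$ of $x$, and the weight it has collected by then is positive and at most $CR$.
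\end{itemize}

\subsection{Light tails}
Suppose that $\alpha=\infty$. Let $m=\lceil L\rceil$ and $\ell=(m+2)R_0$. Choose $w\in[L\ell,2L\ell]$ such that $s/w$ is an integer. Let $\cG_1$ be the event that $\cA$ holds and that, in $[-4N,4N]\times[0,N]$,
\begin{itemize}
\item there are at most $N^3$ points, and all have weight at most $L$;
\item for any distinct points $v_0\preceq\dots\preceq v_m$ of the process, some diamond $[v_i,v_{i+1}]$ has area at least $1/L$.
\end{itemize}
This event holds w.o.p. For the last condition, note that the points $v'\succeq v$ of the box for which $[v,v']$ has area at most $1/L$ fill an area $O(L^{-1}\log N)$. So the expected number of offending sequences is at most $CN^2(CL^{-1}\log N)^m$.

Fix $y\le s-w$ and $k$. Let $\cE_k$ be the event that $\Pi^+$ satisfies $\cG_1$, $\cM_{y+w}$ and $|Y_{y+w}+k|\le c_0$. On $\cE_k$, the two paths from $\cM_{y+w}$ start on opposite sides of the central curve $x=X_t+w/2$ and later meet. So one of them, say $\pi$, meets that curve before time $2N/3$. Its weight, including $k$ if it starts on the right, is at least $S^+-2c_0$.

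Let $\cD$ be the part of the gap covered by the diamonds between consecutive Poisson points of $\pi$. Any one point of $\cD$ can be added to $\pi$. For $v$ in the gap, let $d(v)$ be its horizontal distance to the boundary of the gap. Put
\[
\psi(v)=e^{d(v)/\ell},\qquad \Psi=\int_\cD\psi(v)\,dv .
\]
We claim that
\begin{equation}\label{e:area}
\sup\psi+\sum_{v\in\Pi^+\cap\pi\cap\text{gap}}\psi(v)\le CL^2\Psi .
\end{equation}
Every point of $\pi$ is $R_0$-regular. So by $(*)$, consecutive Poisson points of $\pi$ are at most $R_0$ apart in time. Thus each point $v$ of $\pi$ is within $m+1$ steps, and within time $\ell$, of a diamond of area at least $1/L$. We may take this diamond to lie entirely before or after $v$. If $d(v)>2\ell$, the diamond is contained in the gap and $\psi\ge e^{-2}\psi(v)$ on it, because $X$ is $1$-Lipschitz.

Applied at the central curve, this gives $\sup\psi=e^{w/2\ell}\le e^2L\Psi$. In particular $\Psi\ge N^3$, so the points with $d(v)\le2\ell$ contribute at most $e^2\Psi$ to the sum in \eqref{e:area}. The other points use each diamond $O(L)$ times. This proves \eqref{e:area}.

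Call a point in the gap \emph{pivotal} if its removal lowers $S^+$ by at least $3c_0$. If there is one, then $S^+\ge S+3c_0$. On $\cE_k$, add a point $v\in\cD$ of weight at least $5c_0$. The path $\pi$, rerouted through $v$, has weight at least $S^+ +3c_0$ and is within $2c_0$ of the new maximum. So $v$ is pivotal, and every other pivotal point lies on $\pi$. Apply the Mecke formula to the points of the gap, conditionally on $\Pi$, and use \eqref{e:area}:
\[
\P(\text{some point is pivotal})=\E\sum_{v\text{ pivotal}}\frac{\psi(v)}{\sum_{v'\text{ pivotal}}\psi(v')}\ge\P(\omega\ge5c_0)\,\frac{\P(\cE_k)}{CL^2}.
\]
The law of $\Pi^+$ does not depend on $k$. Hence $\int\P(\cE_k)\,dk=2c_0\P(\cG_1\cap\cM_{y+w})\ge c_0$. By \eqref{e:Phi}, $\Phi(y+w)-\Phi(y)\ge cL^{-2}$. Since $w\le CL^4$, summing over $y$ gives $\Phi(s)\ge csL^{-6}$. This proves Proposition \ref{p:key} for $\alpha=\infty$.

\subsection{Polynomial tails}
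Suppose that $5\le\alpha<\infty$. Now a path may cross the interface steeply, close to a large weight. We compensate by inserting a weight of comparable size, and it suffices to use an infinitesimal gap.

Fix $y\in(0,s)$ and $k$. Consider the paths from either source to $\L_N$ that pass through $(X_t,t)$ and have Lipschitz constant less than $1$. Let $\slack(t)$ be the difference between $S$ and the largest weight of such a path, with $k$ added for the source $(y,0)$.

For $w$ small, depending on $\Pi$ and $t$, the source and the points of the best such path remain ordered in $\Pi^+$. They are then also ordered with respect to any point of the gap at time $t$. So if the gap contains exactly one point, at time $t$ and with weight $\omega$, then $S^+-S\ge(\omega-\slack(t))_+$. Put $\varphi(x)=\E(\omega-x)_+$. Fatou's lemma gives
\begin{equation}\label{e:rate}
\liminf_{w\downarrow0}\frac{\E(S^+-S)}{w}\ge\Lambda(k):=\E\int_0^N\varphi(\slack(t))\,dt .
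\end{equation}

Let $\cG_2$ be the event that $\cA$ holds and all weights in $[-4N,4N]\times[0,N]$ are at most $\sqrt N$. Then $\P(\cG_2)\to1$. Let $\cE_k$ now be the event that $\Pi$ satisfies $\cG_2$, $\cM_y$ and $|Y_y+k|\le c_0$. We claim that
\begin{equation}\label{e:claim}
\P(\cE_k)\le L^C\Lambda(k),
\end{equation}
with $C$ independent of $\e$.

On $\cE_k$, one of the two paths from $\cM_y$ meets the curve $X$ at a point $z=(X_t,t)$ with $0<t\le2N/3$. This path has weight at least $S-2c_0$, and almost surely its slopes lie in $(-1,1)$. Let $R(z)\le2L\sqrt N$ be the least $R$ for which $z$ is $R$-regular.

Suppose that $R(z)=R$. Follow the path up to $z$, and continue along a geodesic from $z$ to $\L_N$. Discard its points with times in $(t,t+R]$. By $(*)$ this costs at most $CR$. By $(*)$ again, the remaining points can be joined through $(X_{t'},t')$, with slopes in $(-1,1)$, for any $t'\in(t,t+R/4)$. Therefore, for a constant $C_1$,
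\begin{equation}\label{e:slack}
\slack(t')\le C_1R\qquad\text{for all }t'\in(t,t+R/4).
\end{equation}
Let $U(R)=\E\int_0^N\mathbf 1\{\slack(t')\le C_1R\}\,dt'$. By the definition of $\Lambda$,
\begin{equation}\label{e:U}
\Lambda(k)\ge C_1R\,\P(\omega>2C_1R)\,U(R).
\end{equation}
For $R=R_0$, \eqref{e:slack}, \eqref{e:U} and \eqref{e:alpha} give $\P(\cE_k,\,R(z)=R_0)\le U(R_0)\le L^C\Lambda(k)$.

If $R(z)=R>R_0$, then by minimality some point $v$ of weight greater than $R/(2L)$ can be reached from $z$ within time $R$. Removing $v$ does not change $X$ up to time $t$ and does not increase $S$. Nor does it affect the paths used for \eqref{e:slack}. So \eqref{e:slack} also holds in $\Pi\setminus\{v\}$, with the interface of that environment. For the times $t'$ in question, this interface is within distance $3R$ of $v$. The Mecke formula now gives
\[
\frac R4\,\P(\cE_k,\,R(z)=R)\le CR^2\,\P\Big(\omega>\frac R{2L}\Big)\,U(R).
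\]
By \eqref{e:alpha}, $\P(\omega>R/(2L))\le L^{\alpha+1}\P(\omega>2C_1R)$ for $R_0\le R\le N$. So \eqref{e:U} gives $\P(\cE_k,\,R(z)=R)\le L^C\Lambda(k)$. Summing over the $O(\log N)$ values of $R$ proves \eqref{e:claim}.

As before, $\int\P(\cE_k)\,dk\ge c_0$ by \eqref{e:merge}. Combining \eqref{e:Phi}, \eqref{e:rate}, \eqref{e:claim} and Fatou's lemma, we see that the lower right derivative of the nondecreasing function $\Phi$ is at least $L^{-C}$ on $(0,s)$. Hence $\Phi(s)\ge sL^{-C}$. This completes the proof of Proposition \ref{p:key}. \qed

\appendix
\section{Standard estimates}\label{s:app}

\subsection{Geometry}
For $|x|\le t$,
\begin{equation}\label{e:parab}
t-x^2/t\le\sqrt{t^2-x^2}\le t-x^2/(2t).
\end{equation}
Let $u\preceq z\preceq v$. Let $t$ be the time between $u$ and $v$, and let $d$ be the horizontal distance from $z$ to the segment joining them. Since $\nu\mapsto\sqrt{1-\nu^2}$ has second derivative at most $-1$,
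\begin{equation}\label{e:bend}
\tau(u,v)-\tau(u,z)-\tau(z,v)\ge2d^2/t .
\end{equation}
Suppose that $u$ is to the left of $u'$ on one horizontal line, and $v$ is to the left of $v'$ on a later one. Exchanging the endings of two crossing paths gives
\begin{equation}\label{e:quad}
T(u,v')+T(u',v)\le T(u,v)+T(u',v').
\end{equation}

In the coordinates $t\pm x$, diamonds are rectangles and their lower halves are right triangles. Take a grid whose mesh is a sufficiently negative power of $N$. Every diamond in $[-N^K,N^K]^2$ then lies between two grid diamonds (the inner one possibly empty) whose lengths are within $1$ of its own. Likewise, its lower half contains the lower half of such a grid diamond. So by monotonicity and a union bound, estimates that hold w.o.p.\ for each fixed diamond hold for all of them at once, up to an error $O(1)$. We call this \emph{discretization}.

\subsection{Poisson processes}
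Let $\mu$ be the law of $\omega$. We use two standard facts \cite{LP18}. The FKG inequality states that increasing square integrable functions of $\Pi$ have nonnegative covariance. The Mecke formula states that, for $f\ge0$,
\[
\E\sum_{v\in\Pi}f(v,\omega_v,\Pi\setminus\{v\})=\iint\E f(v,\omega,\Pi)\,dv\,\mu(d\omega).
\]

\begin{lemma}\label{l:shift}
Let $X_t\in[-\infty,\infty]$ be a measurable function of $t$ and of the points of $\Pi$ with times in $(0,t)$, and let $w>0$. Almost surely no point of $\Pi$ lies on the curve $x=X_t$ or on $x=X_t+w$. For positive times, the process $\widetilde\Pi$ of Lemma \ref{l:delete} has the law of $\Pi$. If $X$ is finite, the same holds for the process $\Pi^+$ of Section \ref{s:gap}.
\end{lemma}

\begin{proof}
The two curves are predictable sets of Lebesgue measure zero, so they contain no points. The process $\widetilde\Pi$ is the image of the restriction of $\Pi$ to a predictable set under a predictable map. At each time, this map carries Lebesgue measure on that set to Lebesgue measure on $\R$. So the compensator of $\widetilde\Pi$ is $dx\,dt\,\mu(d\omega)$. The same is true for $\Pi^+$, if the gap is filled by restricting an independent copy of $\Pi$ and we use the joint filtration. An integer-valued random measure with this deterministic compensator is Poisson \cite[Theorem II.4.8]{JS03}.
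\end{proof}

\subsection{Means and a first concentration bound}
Suppose that a diamond contains a Poisson number of uniform points, with mean $\lambda$. The expected number of ordered chains of $j$ points is $\lambda^j/(j!)^2$. So the longest chain has mean at most $C\sqrt\lambda$, and it exceeds $2e\sqrt\lambda+j$ with probability at most $4^{-j}$.

Applying this to dyadic classes of weights gives $\E T_\tau\le C\tau$, because $\alpha>2$. By superadditivity,
\[
\gamma_M=\lim_{\tau\to\infty}\E T^M_\tau/\tau=\sup_\tau\E T^M_\tau/\tau,\qquad 0<\gamma_1\le\gamma_M\uparrow\gamma<\infty .
\]
For $\tau'\le\tau$, thinning $\Pi$ and rescaling gives $\E T^M_{\tau'}\ge(\tau'/\tau)^2\,\E T^M_\tau$. Hence, for all $M\in[1,\infty]$,
\begin{equation}\label{e:lip}
|\E T^M_\tau-\E T^M_{\tau'}|\le C|\tau-\tau'| .
\end{equation}

\begin{lemma}\label{l:center}
If $\theta$ is admissible, then \eqref{e:unif} holds uniformly in $1\le M\le N^\theta$.
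\end{lemma}

\begin{proof}
Let $e(\tau)=\E T^M_\tau$. By discretization and \eqref{e:lip}, \eqref{e:unif} holds with $e(\tau(u,v))$ in place of $\gamma_M\tau(u,v)$, at every scale larger than $N$. Split a geodesic for $T^M_{2\tau}$ at time $\tau$. Both diamonds have length at most $\tau$, so $e(2\tau)-2e(\tau)\le C(\tau\vee N)^{\theta+\e}$ for all $\tau$. Therefore, for $\tau\le N$,
\[
0\le\gamma_M\tau-e(\tau)=\sum_{j\ge0}2^{-j-1}\big(e(2^{j+1}\tau)-2e(2^j\tau)\big)\le CN^{\theta+\e}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:base}
Every $\theta<1$ sufficiently close to $1$ is admissible.
\end{lemma}

\begin{proof}
Cut the diamond $[\bo,(0,\tau)]$ into slabs of duration $1$. Empty each slab that contains a chain of more than $L$ points. Such a chain lies in a box of bounded area, so w.o.p.\ nothing is removed. The modified passage time depends on at most $N+1$ independent slabs, and each can change it by at most $ML$. Azuma's inequality gives $|T^M_\tau-\E T^M_\tau|\prec M\sqrt N$. This is at most $N^{3/4}$ for $M\le M_0:=N^{1/4}$.

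For $M>M_0$, fix $\beta\in(2,\alpha)$ and sum over $y=2^jM_0\le M$. The bound on chains gives
\[
0\le T^M_\tau-T^{M_0}_\tau\prec\sum_yy\big(Ny^{-\beta/2}+1\big)\le C\big(N^{1-(\beta-2)/8}+M\big).
\]
So every $\theta<1$ with $\theta\ge\max\{\frac34,1-\frac{\beta-2}8\}$ is admissible.
\end{proof}

\end{document}
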